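\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\p}{\phi}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Nonlinear flows with an arbitrary anisotropy]{Existence and uniqueness for nonlinear curvature flows with an arbitrary convex anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove existence, uniqueness and stability of the level set flow $V=F(x,t,\nu,\kappa_\p)$ for every convex surface tension $\p$, in every dimension, with no boundedness assumption on the initial sets. If the speed $F$ does not depend on $x$, it only needs to be continuous and monotone in the curvature. Dependence on $x$ is allowed under a Lipschitz-type condition which covers variable mobilities and forcing terms. The result extends to a class of position-dependent nonsmooth surface tensions, and it fails for a Wulff shape which rotates with the position.
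\end{abstract}

\maketitle

\section{Introduction}

This paper concerns evolutions of sets $t\mapsto E(t)\subset\R^N$, $N\ge2$, which formally obey
\begin{equation}\label{law}
V=F(x,t,\nu,\kappa_\p)\qquad\text{on }\pa E(t).
\end{equation}
Here $\nu$ is the outer unit normal, $V$ is the velocity in that direction, and $F$ is nonincreasing in its last variable. The curvature $\kappa_\p$ is the first variation of $\int_{\pa E}\p(\nu)\,d\mathcal H^{N-1}$, where the \emph{surface tension} $\p$ is convex and positively one-homogeneous. For smooth $\p$ one has $\kappa_\p=\Div\nabla\p(\nu)$. In general $\nabla\p(\nu)$ has to be replaced by a \emph{Cahn--Hoffman field} $z\in\pa\p(\nu)$, and the curvature becomes nonlocal. Besides the linear laws $V=-m(\nu)(\kappa_\p+g)$, standard instances of \eqref{law} are the power laws $V=-|\kappa_\p|^{\alpha-1}\kappa_\p$ and the evaporation--condensation law $V=1-e^{\kappa_\p}$; see the survey \cite{GP4}.

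When $\p$ is of class $C^2$ outside the origin, the level set method gives a unique global evolution \cite{CGG,ES,IS,Giga}. For nonsmooth $\p$ there are two theories valid in all dimensions, and their restrictions are complementary.

The first is due to Chambolle, Morini and Ponsiglione \cite{CMP}, who proved existence and uniqueness up to fattening for $V=-\p(\nu)\kappa_\p$, with $\p$ any norm. They require the distance from $E(t)$ to be a distributional supersolution of a total variation flow. With Novaga \cite{CMNP1,CMNP2} they extended the result to $V=-m(\nu)(\kappa_\p+g(x,t))$, where the mobility $m$ is a norm. The surface tension is general, but the law has to be linear, and the mobility has to be convex and independent of $x$. See \cite{ADMS} for a recent discussion of this theory.

The second is the viscosity theory of Giga and Po\v z\'ar \cite{GP1,GP2}, which builds on \cite{GG,GGP}. It covers all continuous monotone laws $V=F(\nu,\kappa_\p)$, but $\p$ has to be piecewise linear and the initial surface compact. In \cite{GP3} it was extended to $V=F(\nu,\kappa_\p+g(x,t))$ with $F$ Lipschitz in the last variable. It is pointed out there that the stability proof does not allow $F$ to depend explicitly on $x$.

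Thus, for a cylindrical Wulff shape in $\R^3$, neither theory applies to $V=-\kappa_\p^3$, or to $V=-m(\nu)\kappa_\p$ with a nonconvex mobility. The law $V=-m(x)\kappa_\p$ is not covered even for a cube.

We remove these restrictions. We show that the level set flow of \eqref{law} exists, is unique, and depends continuously on $\p$, $F$ and the initial datum, \emph{for every convex $\p$, in every dimension, and for possibly unbounded sets} (Theorems~\ref{th:comp} and~\ref{th:main}). \emph{If $F$ does not depend on $x$, it is only assumed continuous and monotone.} The dependence on $x$ is subject to conditions (F1) and (F2) below, which allow Lipschitz mobilities and forcing terms. We also treat surface tensions depending on $x$, such as $\sum_i a_i(x)\p_i(p)$ with arbitrary convex $\p_i$ (Theorem~\ref{th:inhom}), and we show that some restriction on this dependence is needed (Proposition~\ref{pr:counter}).

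Here is the idea. The law \eqref{law} has no divergence structure, but for \emph{given} $V$ and $\nu$ it prescribes the curvature, and that is an equation in divergence form. We therefore consider the distance from the evolving set in \emph{space-time}, restricted to a hyperplane $\{t=s\}$. A nearest point determines a normal and a velocity, and hence a bound $k$ for the curvature. We ask for a Cahn--Hoffman field with $\Div z\le k$ on the hyperplane. This elliptic inequality is stable under locally uniform convergence of $\p$.

When two evolutions are compared, their contact set may be large, and it cannot be reduced to a point because a small perturbation may change the curvature drastically. We do not try to reduce it. We only make the \emph{relative position} and the two \emph{times} of contact unique. Then the normal and the two velocities are constant on the whole contact set, and an integration by parts compares the curvatures. No information on the facets is needed.

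Several ingredients come from earlier work. Distance formulations go back to Soner \cite{Soner}. The use of distributional inequalities for Cahn--Hoffman fields of distance functions, tested against a positive part with a slowly varying cutoff, is taken from \cite{CMP}. Wulff shapes are used as Minkowski summands to bound the curvature in \cite{CMNP1,CMNP2}. Existence by smooth approximation, with semiconcavity as the link between viscosity and distributional inequalities, follows \cite{CMNP2}. Inf-convolution and doubling of variables are standard \cite{CIL}, and translations are used to control the gradient at contact points in the flattening argument of \cite{GG,GP1}. What is new, to our knowledge, is the elliptic formulation and Lemma~\ref{lm:key}.

Section~\ref{sec:weak} contains the weak formulation and Section~\ref{sec:comp} the comparison principle. Existence and stability are proved in Section~\ref{sec:ex}. Section~\ref{sec:inhom} deals with surface tensions depending on the position.

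\section{A weak formulation of the flow}\label{sec:weak}

\subsection{Preliminaries}
We put $n:=N-1$ and $\cQ:=\R^N\times[0,\infty)$. Distances are Euclidean unless otherwise stated, and the distance from the empty set is $+\infty$. For $E\subset\cQ$ and $K\subset\R^N$ we write $E(t):=\{x:(x,t)\in E\}$ and $E+K:=E+(K\times\{0\})$. Interiors and complements of subsets of $\cQ$ are taken in $\cQ$.

Closed sets $E_j$ converge to a closed set $E$ in the \emph{Kuratowski sense} if $\dist(\cdot,E_j)\to\dist(\cdot,E)$ pointwise. Every sequence of closed sets has a convergent subsequence, whose limit may be empty.

An \emph{anisotropy} is a convex, positively one-homogeneous function $\p:\R^N\to[0,\infty)$. It need not be even or coercive. Its \emph{Wulff shape} $W:=\pa\p(0)$ is compact and convex and contains $0$. We set $R:=\max_{w\in W}|w|$ and recall that
\begin{equation}\label{subd}
\pa\p(p)=\{w\in W: w\cdot p=\p(p)\}.
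\end{equation}
Locally uniform convergence of anisotropies is equivalent to Hausdorff convergence of their Wulff shapes \cite{Sch}. We call $\p$ \emph{smooth} if it is positive and $C^2$ outside the origin.

The assumptions on $F:\cQ\times\mathbb S^{N-1}\times\R\to\R$ are the following.
\begin{itemize}
\item[(F1)] $F$ is nonincreasing in $\kappa$, and for each $T>0$ it is bounded and uniformly continuous on $D_T:=\R^N\times[0,T]\times\mathbb S^{N-1}\times[-T,T]$.
\item[(F2)] For all $T,M>0$ there is $L\ge0$ such that
\[
F\Big(x,t,\nu,\kappa+\frac{r\kappa^2}{M}\Big)-F\Big(y,t,\nu,\kappa-\frac{r\kappa^2}{M}\Big)\le Lr
\]
whenever $0<r\le1$, $|x-y|\le Mr$, $|\kappa|\le M/r$ and $t\le T$.
\end{itemize}

\begin{remark}
If $F$ does not depend on $x$, then (F1) and (F2) just say that $F$ is continuous and nonincreasing in $\kappa$. More generally, given (F1), condition (F2) holds if $F$ is Lipschitz in $x$ uniformly in the other variables. When $F$ does not depend on $\kappa$, (F2) is the usual Lipschitz condition, without which two parallel hyperplanes may collide.

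Both assumptions also hold for
\[
F=-m(x,t,\nu)|\kappa|^{\alpha-1}\kappa+g(x,t,\nu),\qquad\alpha>0,
\]
if $m,g$ are bounded, uniformly continuous and Lipschitz in $x$, and $\inf m>0$. Indeed, since $r|\kappa|/M\le1$, the left-hand side in (F2) is at most $r|\kappa|^\alpha(C-c|\kappa|)+Cr$ for some $c,C>0$.
\end{remark}

The complement of a set moving by \eqref{law} moves according to the \emph{dual} pair
\[
\check\p(p):=\p(-p),\qquad\check F(x,t,\nu,\kappa):=-F(x,t,-\nu,-\kappa).
\]
This pair satisfies the same assumptions, and its Wulff shape is $-W$.

We shall use twice the following elementary fact.

\begin{lemma}\label{lm:ball}
Let $Z$ be a closed subset of a Euclidean space. Let $\Phi$ be $C^2$ near $P_0\in Z$, and suppose that $\Phi|_Z$ has a local minimum at $P_0$. Then for small $\rho>0$, $P_0$ is the only point of $Z$ nearest to $P_\rho:=P_0-\rho\nabla\Phi(P_0)$.
\end{lemma}

\begin{proof}
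For $P\in Z$ near $P_0$ we have $\nabla\Phi(P_0)\cdot(P-P_0)\ge-C|P-P_0|^2$, so that $|P-P_\rho|^2-|P_0-P_\rho|^2\ge(1-2C\rho)|P-P_0|^2$. It remains to note that all nearest points lie within $2\rho|\nabla\Phi(P_0)|$ of $P_0$.
\end{proof}

\subsection{Supersolutions and subsolutions}
Let $E\subset\cQ$ be closed and nonempty, and fix $r\in(0,1]$ and $s\in\R$. The squared distance of $(y,s)$ from $E+rW$ is
\begin{equation}\label{defd}
d(y):=\min\big\{|y-x-rw|^2+(t-s)^2:\ (x,t)\in E,\ w\in W\big\}.
\end{equation}
The function $d(y)-|y|^2$ is concave on $\R^N$. We call a minimizer $(x,t,w)$ a \emph{foot} of $y$, and write $\xi:=y-x-rw$. Let $U$ be the set of those $y$ all of whose feet satisfy $t>0$ and $\xi\ne0$. With such a foot we associate the normal and the velocity
\[
\nu:=\frac{\xi}{|\xi|},\qquad v:=\frac{t-s}{|\xi|}.
\]
Thus $(\nu,-v)$ is an outer normal to $E+rW$ in space-time.

We need to relate the curvature of $E+rW$ to that of $E$. A Wulff shape of radius $\rho$ has curvature $n/\rho$, and the function which sends $n/(\rho+r)$ to $n/\rho$ is
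\[
\Theta_r(c):=\frac{nc}{n-rc},\qquad c<\frac nr.
\]
It is increasing, and
\begin{equation}\label{Theta}
\Theta_r>-\frac nr,\qquad\Theta_r(c)\ge c+\frac{rc^2}{3n}\quad\text{for }-\frac{2n}r\le c<\frac nr.
\end{equation}
For $y\in U$ we define the largest curvature compatible with $V\le F$:
\begin{equation}\label{defk}
k(y):=\sup\Big\{c<\frac nr:\ v\le F(x,t,\nu,\Theta_r(c))\text{ for some foot of }y\Big\}\in\Big[-\infty,\frac nr\Big].
\end{equation}
By monotonicity, every $c<k(y)$ belongs to the set in \eqref{defk}. Lemma~\ref{lm:usc} below shows that $U$ is open and that $k$ is upper semicontinuous. In the next definition, the prefixes super- and sub- are used as in \cite{CMP}.

\begin{definition}\label{def}
A closed set $E\subset\cQ$ is a \emph{supersolution} of \eqref{law} if it is empty or has the following two properties.
\begin{itemize}
\item[(a)] Every $(x,t)\in E$ with $t>0$ is a limit of points $(x_j,t_j)\in E$ with $t_j<t$.
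\item[(b)] For all $r\in(0,1]$ and $s\in\R$ there is $z\in L^\infty(U;\R^N)$ with $z\in\pa\p(\nabla d)$ a.e.\ and $\Div z\le k$ in $U$, that is,
\begin{equation}\label{ineq}
-\int_Uz\cdot\nabla\eta\,dy\le\int_Uk\,\eta\,dy\qquad\text{for all }\eta\in C_c^\infty(U),\ \eta\ge0.
\end{equation}
\end{itemize}
An open set $A\subset\cQ$ is a \emph{subsolution} if $A^c$ is a supersolution for $(\check\p,\check F)$.

A supersolution $E$ is a \emph{solution} starting from a closed set $E^0$ if $A:=\operatorname{int}E$ is a subsolution, $E(0)\subset E^0$ and $\operatorname{int}E^0\subset A(0)$.

A continuous function $u:\cQ\to\R$ is a \emph{level set solution} if, for every $\lambda\in\R$, $\{u\le\lambda\}$ is a supersolution and $\{u<\lambda\}$ is a subsolution.
\end{definition}

We write $(\p_j,F_j)\to(\p,F)$ if $\p_j\to\p$ and $F_j\to F$ locally uniformly, $F_j$ and $F$ satisfy (F1), and $\sup_j\sup_{D_T}|F_j|<\infty$ for each $T$. The $F_j$ are not required to satisfy (F2).

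\begin{lemma}\label{lm:usc}
Let $(\p_j,F_j)\to(\p,F)$, and let $E_j\to E\neq\emptyset$ in the Kuratowski sense. Fix $r,s$, and let $d_j,U_j,k_j$ correspond to $(E_j,\p_j,F_j)$. If $y_j\to y$, then $d_j(y_j)\to d(y)$, the feet of $y_j$ stay bounded, and their limit points are feet of $y$. If moreover $y\in U$, then $y_j\in U_j$ for large $j$ and $\limsup_jk_j(y_j)\le k(y)$.
\end{lemma}

\begin{proof}
A foot of $y$ is a limit of competitors for $d_j(y_j)$, so $\limsup_jd_j(y_j)\le d(y)$. Hence the feet of $y_j$ are bounded. Their limit points are competitors for $d(y)$. This proves the first assertion, and also that $y_j\in U_j$ for large $j$ if $y\in U$.

If $c<\limsup_jk_j(y_j)$, then for infinitely many $j$ some foot of $y_j$ satisfies $v_j\le F_j(x_j,t_j,\nu_j,\Theta_r(c))$. Passing to a limit foot we get $k(y)\ge c$.
\end{proof}

\section{Comparison results}\label{sec:comp}

We first bound the speed at which a supersolution can expand. Only (F1) is needed for this.

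\begin{lemma}\label{lm:barrier}
Let $E$ be a supersolution, $T>0$ and $r\in(0,1]$. Let $C_r$ be the supremum of $F^+(x,t,\nu,-n/r)$ over all $x,\nu$ and $t\le T$, and put $G:=E+rW$. Then for $0\le t_1\le t_2\le T$,
\begin{equation}\label{lip}
\dist(y,G(t_1))\le C_r(t_2-t_1)\qquad\text{for all }y\in G(t_2).
\end{equation}
In particular,
\begin{equation}\label{mod}
\dist(x,E(t_1))\le\omega(t_2-t_1)\qquad\text{for all }x\in E(t_2),
\end{equation}
where $\omega(\tau):=\inf_{0<r\le1}(rR+C_r\tau)$ tends to $0$ as $\tau\to0$.
\end{lemma}

\begin{proof}
Suppose that $y\in G(t_2)$ and $\dist(y,G(t_1))>C(t_2-t_1)$ with $C>C_r$. Let $t^*\in(t_1,t_2]$ be the first time after $t_1$ at which $y\in G(t)$. The set $G$ inherits property (a). Hence, for small $\alpha>0$, the minimum of
\[
\Phi(a,t):=|a-y|+C(t-t_1)+\frac{\alpha}{t^*-t}
\]
on $G\cap\{t_1\le t<t^*\}$ is smaller than $\dist(y,G(t_1))$. It is attained at a point $(\bar a,\bar t)$ with $t_1<\bar t<t^*$ and $\bar a\ne y$.

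By Lemma~\ref{lm:ball}, for small $\rho$ this is the only point of $G$ nearest to $(\bar y,s):=(\bar a,\bar t)-\rho\nabla_{a,t}\Phi(\bar a,\bar t)$. All feet of $\bar y$ therefore have $t=\bar t$, $|\xi|=\rho$ and $v=\pa_t\Phi>C_r$. By Lemma~\ref{lm:usc}, all points near $\bar y$ are in $U$, and their feet satisfy $t<T$ and $v>C_r$. Since $\Theta_r>-n/r$, we get $k=-\infty$ near $\bar y$. This contradicts \eqref{ineq} and proves \eqref{lip}. Estimate \eqref{mod} follows because $0\in W$.
\end{proof}

The next lemma plays the role of the theorem on sums in the theory of viscosity solutions.

\begin{lemma}\label{lm:key}
Assume \textup{(F1)}. Let $E$ be a supersolution, $A$ a subsolution and $r\in(0,1]$. Put $G:=E+rW$, $G':=A^c-rW$ and
\[
Z:=\overline{\{(b-a,t,t'):\ (a,t)\in G,\ (b,t')\in G'\}}.
\]
Let $\Phi(\zeta,t,t')$ be $C^2$ near $P_0=(\zeta_0,t_0,t_0')\in Z$, where $t_0,t_0'>0$, and let $\Phi|_Z$ have a local minimum at $P_0$. Write $\nabla\Phi(P_0)=(\nu,v,-v')$ and assume $|\nu|=1$.

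Then there are $\kappa\in[-n/r,n/r]$ and sequences $x_j,x_j'\in\R^N$ such that $\limsup_j|x_j-x_j'|\le|\zeta_0|+2rR$ and
\begin{equation}\label{key}
\begin{aligned}
v&\le\liminf_jF\Big(x_j,t_0,\nu,\kappa+\frac{r\kappa^2}{3n}\Big),\\
v'&\ge\limsup_jF\Big(x_j',t_0',\nu,\kappa-\frac{r\kappa^2}{3n}\Big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: freezing the normal and the velocities.}
We apply Lemma~\ref{lm:ball} with the squared norm $\frac12|\zeta|^2+t^2+t'^2$. For small $\rho>0$ and
\[
(e,s,s'):=(\zeta_0-2\rho\nu,\ t_0-\rho v,\ t_0'+\rho v'),
\]
it shows that $P_0$ is the only minimizer on $Z$ of
\[
\Psi(\zeta,t,t'):=\tfrac12|\zeta-e|^2+(t-s)^2+(t'-s')^2.
\]
Let $m:=\Psi(P_0)$, and set
\[
d_1(y):=\dist^2((y,s),G),\qquad d_2(y):=\dist^2((y+e,s'),G').
\]
Let $U_1,k_1,z_1$ be given by Definition~\ref{def} for $E$. Let $U_2,k_2,z_2$ be the corresponding objects for $A^c$ and the dual pair, translated in the same way as $d_2$.

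For $(a,t)\in G$ and $(b,t')\in G'$ put $\xi:=y-a$ and $\xi':=y+e-b$. The parallelogram identity gives
\begin{equation}\label{par}
|\xi|^2+(t-s)^2+|\xi'|^2+(t'-s')^2=\Psi(b-a,t,t')+\tfrac12|\xi+\xi'|^2.
\end{equation}
The last term vanishes for a suitable $y$, so $\inf(d_1+d_2)=m$.

Now let $y_j$ be any sequence, possibly unbounded, with $(d_1+d_2)(y_j)\to m$, and choose any feet for $d_1$ and $d_2$. By \eqref{par} and the uniqueness of the minimizer, $(b_j-a_j,t_j,t_j')\to P_0$ and $\xi_j+\xi_j'\to0$. Since $\xi_j-\xi_j'=b_j-a_j-e\to2\rho\nu$, we get $\xi_j\to\rho\nu$ and $\xi_j'\to-\rho\nu$. The times, normals and velocities of the feet thus satisfy
\begin{equation}\label{freeze}
(t_j,\nu_j,v_j)\to(t_0,\nu,v),\qquad(t_j',\nu_j',v_j')\to(t_0',-\nu,-v'),
\end{equation}
and their base points satisfy $\limsup_j|x_j-x_j'|\le|\zeta_0|+2rR$. In particular, the open set $O_\theta:=\{d_1+d_2<m+2\theta\}$ lies in $U_1\cap U_2$ for small $\theta>0$.

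\emph{Step 2: $\sup_{O_\theta}(k_1+k_2)\ge0$ for all such $\theta$.}
Otherwise $\Div(z_1+z_2)\le-c$ in $O_\theta$ for some $c>0$. Let $g:=(m+\theta-d_1-d_2)^+$. This function is bounded, locally Lipschitz, supported in $O_\theta$, and not identically zero. We have $z_1\in\pa\p(\nabla d_1)$ and $-z_2\in\pa\p(-\nabla d_2)$. By monotonicity of $\pa\p$, it follows that $(z_1+z_2)\cdot\nabla g\le0$ a.e.\ in $O_\theta$.

For $\beta,\e>0$ let $\chi(y):=(\exp(-\beta|y|)-\e)^+$. The function $g\chi$ is Lipschitz with compact support in $O_\theta$, so it can be used as a test function:
\[
c\int g\chi\le\int(z_1+z_2)\cdot\nabla(g\chi)\le\int g\,(z_1+z_2)\cdot\nabla\chi\le2R\beta\int g\exp(-\beta|y|).
\]
Letting $\e\to0$ we obtain $c\le2R\beta$, which is false for small $\beta$.

\emph{Step 3: conclusion.}
By Step 2 there are $y_j$ with $(d_1+d_2)(y_j)\to m$ and $\liminf_j(k_1+k_2)(y_j)\ge0$. Since $k_1,k_2\le n/r$, along a subsequence $k_1(y_j)\to\kappa\in[-n/r,n/r]$ and $\liminf_jk_2(y_j)\ge-\kappa$. Choose $c_j<k_1(y_j)$ and $c_j'<k_2(y_j)$ with $c_j\to\kappa$ and $c_j'\to-\kappa$. By \eqref{defk} and \eqref{Theta}, for large $j$ there are feet such that
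\[
v_j\le F\Big(x_j,t_j,\nu_j,c_j+\frac{rc_j^2}{3n}\Big),\qquad
-v_j'\ge F\Big(x_j',t_j',-\nu_j',-c_j'-\frac{r(c_j')^2}{3n}\Big).
\]
Now \eqref{key} follows from \eqref{freeze} and the uniform continuity in (F1).
\end{proof}

\begin{theorem}\label{th:comp}
Let $\p$ be any anisotropy and let $F$ satisfy \textup{(F1)} and \textup{(F2)}. For each $T>0$ there is $c_T>0$ such that, for every supersolution $E$ and every subsolution $A$,
\begin{equation}\label{comp}
\dist(E(t),A^c(t))\ge c_T\min\{\dist(E(0),A^c(0)),1\}\qquad\text{for }0\le t\le T.
\end{equation}
If $F$ does not depend on $x$, then $\dist(E(t),A^c(t))\ge\dist(E(0),A^c(0))$ for all $t\ge0$, and this holds for the distance induced by any norm.
\end{theorem}

\begin{proof}
Let $\delta(t):=\dist(E(t),A^c(t))$ and $M:=\max\{6n,2(1+R)\}$. Let $L$ be given by (F2) for $T+1$ and $M$, and put $\lambda:=L+1$. We claim that for $\bar t\le T$ and $r\in(0,1]$,
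\begin{equation}\label{claim}
\delta(\bar t)\ge2(1+R)r\quad\Longrightarrow\quad\delta\ge r\ \text{ on }[\bar t,\bar t+1/(2\lambda)].
\end{equation}
Finitely many iterations of \eqref{claim} give \eqref{comp}.

Let $G,G',Z$ be as in Lemma~\ref{lm:key}, and let $f(t):=\dist(G(t),G'(t))$. Then $f\le\delta$ and $f(\bar t)\ge2r$. By Lemma~\ref{lm:barrier} there is $C>0$ such that
\begin{equation}\label{back}
|b-a|\ge f(\tau)-C(t-\tau)-C(t'-\tau)
\end{equation}
whenever $(a,t)\in G$, $(b,t')\in G'$ and $t,t'\in[\tau,T+1]$.

Suppose that $t^*:=\inf\{t\ge\bar t:f(t)<r\}\le\bar t+1/(2\lambda)$. By \eqref{back}, $f(\tau)\le r+2C(t^*-\tau)$ for $\tau\in[\bar t,t^*]$. In particular $t^*>\bar t$. Since $\lambda r(t^*-\bar t)\le r/2$, we can choose $\tau\in(\bar t,t^*)$ and then $\alpha>0$ so that
\[
\mu:=f(\tau)+\lambda r(\tau-\bar t)+\frac\alpha{t^*-\tau}<2r.
\]
Let $\bar Z$ be defined like $Z$, using only points of $G$ and $G'$ with $t,t'\ge\bar t$. The two sets agree in $\{t,t'>\bar t\}$. The function
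\[
\Phi(\zeta,t,t'):=|\zeta|+\lambda r(t-\bar t)+\frac\alpha{t^*-t}+\frac{(t-t')^2}{2\e}
\]
attains its minimum on $\bar Z\cap\{t<t^*\}$ at some $(\zeta_0,t_0,t_0')$, and the minimum is at most $\mu$. Hence
\[
|\zeta_0|\le\mu,\qquad t_0\le t^*-\alpha/\mu,\qquad|t_0-t_0'|\le\sqrt{2\mu\e}.
\]
For small $\e$ we also have $t_0'<t^*$. We apply \eqref{back} to triples approximating the minimizer, once with $\tau=\min\{t,t'\}$ and once with $\tau=\bar t$. This gives
\[
|\zeta_0|\ge r-C|t_0-t_0'|,\qquad\mu\ge2r-C(t_0-\bar t)-C(t_0'-\bar t).
\]
For small $\e$, the first inequality shows that $\zeta_0\ne0$, and the second that $t_0,t_0'>\bar t$.

So Lemma~\ref{lm:key} applies, and $v-v'=\pa_t\Phi+\pa_{t'}\Phi\ge\lambda r$. We have $|\kappa|\le M/r$, and $|x_j-x_j'|\le Mr$ for large $j$. We subtract the inequalities in \eqref{key} and use monotonicity and (F2). Since $r$ is fixed, (F1) allows us to replace $t_0'$ by $t_0$ with an error which vanishes with $\e$. We obtain $\lambda r\le Lr+o(1)$ as $\e\to0$, a contradiction. This proves \eqref{claim}.

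If $F$ does not depend on $x$, all spatial translates of $E$ are supersolutions. Applying \eqref{comp} to them gives the inclusion of Minkowski differences
\[
\{b-a:a\in E(t),\ b\in A^c(t)\}\subset\overline{\{b-a:a\in E(0),\ b\in A^c(0)\}},
\]
and the last assertion follows.
\end{proof}

\section{Existence via smooth anisotropies}\label{sec:ex}

\subsection{Stability of supersolutions}

\begin{proposition}\label{pr:stab}
Let $(\p_j,F_j)\to(\p,F)$, and let $E_j$ be supersolutions for $(\p_j,F_j)$ which converge to $E$ in the Kuratowski sense. Then $E$ is a supersolution for $(\p,F)$, and every point of $E(0)$ is a limit of points of $E_j(0)$.
\end{proposition}

\begin{proof}
We may assume $E\neq\emptyset$. On bounded time intervals the $E_j$ satisfy \eqref{mod} with a common modulus $\omega$. This gives property (a) and the assertion on $E(0)$.

Fix $r,s$, and let $z_j$ be the field given by (b) for $E_j$, extended by zero outside $U_j$. Along a subsequence, $z_j\to z$ weakly-$*$ in $L^\infty$. By Lemma~\ref{lm:usc}, $d_j\to d$ locally uniformly, and each compact subset of $U$ lies in $U_j$ for large $j$. Since the functions $d_j-|y|^2$ are concave, $\nabla d_j\to\nabla d$ a.e.\ and locally boundedly.

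We can therefore pass to the limit in the relations $z_j\cdot\nabla d_j=\p_j(\nabla d_j)$ and $z_j\cdot p\le\p_j(p)$, $p\in\R^N$. By \eqref{subd}, $z\in\pa\p(\nabla d)$ a.e.\ in $U$. Finally $k_j\le n/r$ and $\limsup_jk_j\le k$, so \eqref{ineq} follows from Fatou's lemma.
\end{proof}

\subsection{The smooth case}
For smooth $\p$, the level set equation of \eqref{law} is
\begin{equation}\label{pde}
u_t+|\nabla u|\,F\Big(x,t,\frac{\nabla u}{|\nabla u|},\tr\big(D^2\p(\nabla u)D^2u\big)\Big)=0.
\end{equation}

\begin{proposition}\label{pr:smooth}
Let $\p$ be smooth and let $F$ satisfy \textup{(F1)}. Let $u\in C(\cQ)$ satisfy the viscosity supersolution inequality for \eqref{pde} in $\{t>0\}$, for all test functions with nonzero spatial gradient. Then every nonempty set $E=\{u\le\lambda\}$ has property \textup{(b)}.
\end{proposition}

\begin{proof}
\emph{Step 1.} We recall a standard fact. If $\psi$ is smooth and $\psi|_E$ has a local maximum at $P_0=(x_0,t_0)$, with $t_0>0$ and $\nabla\psi(P_0)\ne0$, then
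\begin{equation}\label{visc}
-\frac{\psi_t}{|\nabla\psi|}\le F\Big(x_0,t_0,\frac{\nabla\psi}{|\nabla\psi|},\tr\big(D^2\p(\nabla\psi)D^2\psi\big)\Big)\qquad\text{at }P_0.
\end{equation}
Indeed, we may assume that the maximum is strict. With $\theta_j(\tau):=\exp(j(\tau-\lambda))/j$, the functions $\theta_j(u)-\psi$ have local minima at points $P_j\to P_0$. There $u$ is touched from below by $\theta_j^{-1}(\psi+\mathrm{const})$. Both sides of \eqref{visc} are invariant under such a reparametrization of $\psi$, because $D^2\p$ is $(-1)$-homogeneous and $D^2\p(p)p=0$. So the inequality holds at $P_j$, and hence at $P_0$.

\emph{Step 2: a pointwise inequality.}
By Alexandrov's theorem, $d$ has a second order expansion at a.e.\ $y_0\in U$. Fix such a point and a foot $(x_0,t_0,w_0)$, with associated $\xi,\nu,v$. Put
\[
p:=\nabla d(y_0)=2\xi,\qquad X:=D^2d(y_0),\qquad Q:=D^2\p(p).
\]
We claim that
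\begin{equation}\label{pointwise}
\tr(QX)\le k(y_0).
\end{equation}
Minimality with respect to $w$ gives $w_0=\nabla\p(p)$. For small $q$, the point $w:=\nabla\p(p+q)\in W$ satisfies $w-w_0=Qq+o(|q|)$. By Euler's identity it also satisfies
\[
p\cdot(w-w_0)=\p(p+q)-q\cdot\nabla\p(p+q)-\p(p)=-\tfrac12Qq\cdot q+o(|q|^2).
\]
If $(x_0+h,t)\in E$, then \eqref{defd} gives $d(y_0+h+r(w-w_0))\le|\xi|^2+(t-s)^2$. Expanding $d$, we get
\begin{multline}\label{expand}
p\cdot h+\tfrac12X(h+rQq)\cdot(h+rQq)-\tfrac r2Qq\cdot q\\
\le(t-s)^2-(t_0-s)^2+o(|h|^2+|q|^2).
\end{multline}
Given a matrix $J$, take $q=Jh$ and set
\[
Y:=(I+rQJ)^TX(I+rQJ)-rJ^TQJ.
\]
For each $\e>0$, the function $p\cdot h+\frac12(Y-\e I)h\cdot h-(t-s)^2$, where $h=x-x_0$, has a local maximum on $E$ at $(x_0,t_0)$. Using \eqref{visc} and letting $\e\to0$, we obtain
\begin{equation}\label{vY}
v\le F(x_0,t_0,\nu,\tr(QY)).
\end{equation}

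Since $Q\ge0$ and $Qp=0$, we can write $Q=\sum_l\sigma_l\otimes\sigma_l$ with at most $n$ linearly independent vectors $\sigma_l$. Choose $q_l$ with $q_l\cdot\sigma_i=\delta_{li}$, so that $Qq_l=\sigma_l$ and $Qq_l\cdot q_l=1$. Taking $h=0$, $t=t_0$ and $q$ parallel to $q_l$ in \eqref{expand} gives
\begin{equation}\label{upper}
rX\sigma_l\cdot\sigma_l\le Qq_l\cdot q_l.
\end{equation}
Hence $\tr(QX)\le n/r$. Moreover, if $J$ is chosen so that $J\sigma_l=\beta_lq_l$ for given $\beta_l\in\R$, then
\begin{equation}\label{diag}
Y\sigma_l\cdot\sigma_l=(1+r\beta_l)^2X\sigma_l\cdot\sigma_l-r\beta_l^2\,Qq_l\cdot q_l.
\end{equation}
Let $c<\tr(QX)$, and take all $\beta_l$ equal to $\beta:=c/(n-rc)$. Summing \eqref{diag} over $l$ gives
\[
\tr(QY)\ge(1+r\beta)^2c-nr\beta^2=\Theta_r(c).
\]
By \eqref{vY}, $c\le k(y_0)$. This proves \eqref{pointwise}.

\emph{Step 3: the distributional inequality.}
Let $z:=\nabla\p(\nabla d)$ and $0\le\eta\in C_c^\infty(U)$. By Lemma~\ref{lm:usc}, $|\nabla d|=2|\xi|\ge c_0>0$ a.e.\ on the support of $\eta$. Composing $\p$ with a suitable convex function which is constant near $0$, we get a convex $\tilde\p\in C^2(\R^N)$ equal to $\p$ on $\{|p|\ge c_0/2\}$.

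The mollifications $d_\e$ of $d$ have locally bounded gradients and satisfy $D^2d_\e\le2I$. Their first and second derivatives converge a.e.\ to the pointwise derivatives of $d$ \cite[Section 6.4]{EG}. Hence the functions
\[
\Div\nabla\tilde\p(\nabla d_\e)=\tr\big(D^2\tilde\p(\nabla d_\e)D^2d_\e\big)
\]
are uniformly bounded above on the support of $\eta$. They converge there a.e.\ to $\tr(D^2\p(\nabla d)D^2d)$, which is at most $k$ by Step 2. Fatou's lemma gives \eqref{ineq}.
\end{proof}

\subsection{The level set flow}
We can now prove the main result.

\begin{theorem}\label{th:main}
Let $\p$ be any anisotropy, let $F$ satisfy \textup{(F1)} and \textup{(F2)}, and let $u^0:\R^N\to\R$ be uniformly continuous.
\begin{itemize}
\item[(i)] There is exactly one level set solution $u$ of \eqref{law} with $u(\cdot,0)=u^0$. It is uniformly continuous on $\R^N\times[0,T]$ for each $T$.
\item[(ii)] If $\tilde u$ is a level set solution with $\tilde u(\cdot,0)\ge u^0$, then $\tilde u\ge u$. The same holds with both inequalities reversed.
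\item[(iii)] Let $(\p_j,F_j)\to(\p,F)$, and let $u_j$ be level set solutions for $(\p_j,F_j)$ with $u_j(\cdot,0)\to u^0$ locally uniformly. Then $u_j\to u$ locally uniformly in $\cQ$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Comparison and continuity.}
Let $u$ be a level set solution starting from $u^0$, let $\tilde u$ be as in (ii), and let $\lambda<\mu$. Since $u^0$ is uniformly continuous, the sets $\{\tilde u\le\lambda\}$ and $\{u\ge\mu\}$ are at positive distance at time $0$. By Theorem~\ref{th:comp} they are disjoint, so $\tilde u\ge u$. The reverse case is symmetric. This proves (ii) and uniqueness.

For $\tilde u=u$, the initial distance has a positive lower bound depending only on $\mu-\lambda$. By \eqref{comp} and \eqref{mod}, the same is true of the space-time distance between $\{u\le\lambda\}$ and $\{u\ge\mu\}$ in $\R^N\times[0,T]$. This is uniform continuity.

\emph{Convergence.}
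Let $u_j$ be as in (iii). From any subsequence we can extract a further one along which, for all rational $\lambda$,
\[
\{u_j\le\lambda\}\to E_\lambda,\qquad\{u_j\ge\lambda\}\to B_\lambda
\]
in the Kuratowski sense. By Proposition~\ref{pr:stab}, $E_\lambda$ is a supersolution with $E_\lambda(0)\subset\{u^0\le\lambda\}$, and $B_\lambda^c$ is a subsolution with $B_\lambda(0)\subset\{u^0\ge\lambda\}$. By Theorem~\ref{th:comp}, $E_\lambda\cap B_\mu=\emptyset$ for $\lambda<\mu$. By \eqref{mod} and the local boundedness of $u^0$, no point lies in all the $E_\lambda$, and no point lies in all the $B_\lambda$.

Let $P_j\to P$ in $\cQ$. Then $P\in E_\lambda$ if $\lambda>\liminf_ju_j(P_j)$, and $P\in B_\mu$ if $\mu<\limsup_ju_j(P_j)$. Hence $u_j(P_j)$ has a finite limit. As this holds for every convergent sequence $P_j$, the $u_j$ converge locally uniformly to a continuous function $u$, and $u(\cdot,0)=u^0$.

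We have $\{u<\mu\}\subset E_\mu\subset\{u\le\mu\}$. So for every real $\lambda$, the set $\{u\le\lambda\}$ is the decreasing limit of the $E_\mu$ as $\mu\downarrow\lambda$. It is a supersolution by Proposition~\ref{pr:stab}. Likewise $\{u<\lambda\}$ is a subsolution. Thus $u$ is a level set solution, and by uniqueness the whole sequence converges.

\emph{Existence.}
It remains to exhibit one sequence as in (iii). Let $\varrho_j$ be a smooth approximate identity on $SO(N)$, and define the smooth anisotropies
\begin{equation}\label{reg}
\p_j(p):=\Big(1-\frac1j\Big)\int_{SO(N)}\p(Op)\varrho_j(O)\,dO+\frac{|p|}j.
\end{equation}
Let $F_j$ be obtained from $F$ by truncating the variables $t$ and $\kappa$ at level $j$, and then mollifying in $(x,\kappa)$ at scale $1/j$. Then $(\p_j,F_j)\to(\p,F)$. Each $F_j$ is bounded by a constant $K_j$ and is Lipschitz in $(x,\kappa)$. Choose $u_j^0\in C_c^\infty(\R^N)$ converging to $u^0$ locally uniformly.

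For these data, the nonlinearity $H_j(x,t,p,X)$ in \eqref{pde}, extended by $0$ at $p=0$, is continuous and degenerate elliptic. It satisfies
\[
|H_j|\le K_j|p|,\qquad|H_j(x,t,p,X)-H_j(y,t,p,X)|\le L_j|x-y||p|.
\]
So the structure condition \cite[(3.14)]{CIL} holds, and viscosity sub- and supersolutions on bounded cylinders satisfy the comparison principle \cite[Theorem 8.2]{CIL}. The minimum and the maximum of $u_j^0$ over $\{y:|y-x|\le K_jt\}$ are a subsolution and a supersolution. Both vanish for large $|x|$, locally uniformly in $t$. Perron's method thus gives a continuous viscosity solution $u_j$ with datum $u_j^0$.

Comparing with the same barriers started at time $t-\tau$, we find
\[
\min_{|y-x|\le K_j\tau}u_j(y,t-\tau)\le u_j(x,t)\le\max_{|y-x|\le K_j\tau}u_j(y,t-\tau).
\]
Hence $\{u_j\le\lambda\}$ and $\{u_j\ge\lambda\}$ have property (a). Property (b) follows from Proposition~\ref{pr:smooth}, applied to $u_j$ and, with the dual pair, to $-u_j$. So $u_j$ is a level set solution.
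\end{proof}

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{th:main}, $\{u\le\lambda\}$ is the largest supersolution $E$ with $E(0)\subset\{u^0\le\lambda\}$. In particular it depends only on that initial set. For all but countably many $\lambda$, it is the unique solution starting from $\{u^0\le\lambda\}$.
\end{corollary}

\begin{proof}
By Theorem~\ref{th:comp}, any such $E$ lies in $\{u<\mu\}$ for all $\mu>\lambda$. This proves the first assertion.

The values of $u$ and $u^0$ at their local extrema form a countable set. For any other $\lambda$, the set $\{u<\lambda\}$ is the interior of $\{u\le\lambda\}$ and is dense in it, and the same holds for $u^0$. Hence $\{u\le\lambda\}$ is a solution. If $E$ is another one, Theorem~\ref{th:comp} gives $\{u\le\mu\}\subset\operatorname{int}E$ for all $\mu<\lambda$. Thus $\{u<\lambda\}\subset E\subset\{u\le\lambda\}$, and since $E$ is closed, $E=\{u\le\lambda\}$.
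\end{proof}

\begin{remark}[Consistency]
For smooth $\p$, the usual viscosity solutions \cite{CGG,IS,Giga} have property (a) by comparison with shrinking balls, and property (b) by Proposition~\ref{pr:smooth}. So they coincide with the solutions constructed here. The level set flows of \cite{CMP,CMNP1} and of \cite{GP1,GP2,GP3} are limits of viscosity solutions with smooth anisotropies; see \cite{CMNP1,CMNP2} and \cite{GP1,GP3}. By Theorem~\ref{th:main}(iii), they also coincide with ours whenever the law satisfies (F1) and (F2).
\end{remark}

\section{Surface tensions depending on the position}\label{sec:inhom}

Now let $\p(x,\cdot)$ be an anisotropy for each $x$. We call $\p$ smooth if, for $p\ne0$, it is positive and $C^1$, and $\nabla_p\p$ is $C^1$. In that case the curvature in \eqref{pde} becomes
\begin{equation}\label{curvx}
\tr\big(D_p^2\p(x,\nabla u)D^2u\big)+b(x,\nabla u),\qquad b:=\sum_i\pa_{x_i}\pa_{p_i}\p.
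\end{equation}

\subsection{A counterexample}
Theorem~\ref{th:main} does not extend to all Wulff shapes which vary smoothly with $x$, even for the law $V=-\kappa_\p$.

\begin{proposition}\label{pr:counter}
Let $N=2$, let $O(\theta)$ be the rotation by the angle $\theta$, and let $\p(x,p):=\|O(x_1)p\|_{\ell^1}$. Let $\psi_j$ be any norms, $C^\infty$ outside the origin, which converge to $\|\cdot\|_{\ell^1}$, and put $\p_j(x,p):=\psi_j(O(x_1)p)$. Then the level set equations of $V=-\kappa_{\p_j}$ have classical solutions $u_j$ with $u_j(x,0)=x_1$, and no subsequence of $(u_j)$ converges locally uniformly.
\end{proposition}

\begin{proof}
Let $\gamma_j(\theta):=\psi_j(\cos\theta,\sin\theta)$. For increasing functions of $x_1$ alone, \eqref{curvx} equals $\gamma_j'(x_1)$ by Euler's identity. The equation is then $u_t=\gamma_j'(x_1)u_{x_1}$. Its solution $u_j$ is smooth, has positive derivative in $x_1$, and is constant along the curves $\dot x_1=-\gamma_j'(x_1)$.

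By convexity, $\gamma_j'(\theta)\to\operatorname{sign}(\theta)(\cos\theta-|\sin\theta|)$ locally uniformly in $0<|\theta|\le1/4$, and there $\cos\theta-|\sin\theta|>2/3$. Hence, for small $\e>0$ and large $j$, the curves starting at $\pm1/4$ enter $[-\e,\e]$ before time $1/2$ and do not leave it. So $u_j(\cdot,1/2)$ takes both values $\pm1/4$ at points which tend to the origin.
\end{proof}

\subsection{Fixed singular directions}
In the example, the directions in which $\p(x,\cdot)$ is singular move with $x$. The following assumptions, with a constant $\Lambda\ge1$, exclude this.
\begin{itemize}
\item[(A1)] $\p(x,p)\le\Lambda|p|$, and $(1+\Lambda\min\{|x-y|,1\})\p(x,\cdot)-\p(y,\cdot)$ is convex for all $x,y$.
\item[(A2)] $\p$ is differentiable in $x$. The map $\nabla_x\p(x,\cdot)$ is $\Lambda$-Lipschitz, and the map $\nabla_x\p(x,\cdot)-\nabla_x\p(y,\cdot)$ is $\Lambda|x-y|$-Lipschitz.
\end{itemize}
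They hold for finite sums $\sum_ia_i(x)\p_i(p)$ of arbitrary anisotropies, if $a_i\in W^{2,\infty}(\R^N)$ and $\inf a_i>0$.

Let $W$ be the Wulff shape of $\p(0,\cdot)$. From now on $n$ denotes a large constant depending only on $N$ and $\Lambda$, which is fixed in the proof below. We make three changes in Definition~\ref{def}:
\begin{itemize}
\item $U$ is replaced by $U\cap\{d<r^2\}$;
\item in \eqref{defk}, $\Theta_r(c)$ is replaced by $\Theta_r(c)-nr$;
\item in (b) we ask, for each $e\in\R^N$ with $|e|\le3r$, for a field satisfying \eqref{ineq} and $z(y)\in\pa_p\p(y-e,\nabla d(y))$ a.e.
\end{itemize}

\begin{theorem}\label{th:inhom}
Let $\p$ satisfy \textup{(A1)} and \textup{(A2)}. Let $F$ satisfy \textup{(F1)} and \textup{(F2)}, and be uniformly Lipschitz in $\kappa$ on each $D_T$. Then estimate \eqref{comp}, Theorem~\ref{th:main} and Corollary~\ref{cor} hold, where in \textup{(iii)} the $\p_j$ satisfy \textup{(A1)} and \textup{(A2)} with the same $\Lambda$. The level set solution is a limit of viscosity solutions of smooth problems, and it does not depend on the choice of the large constant $n$.
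\end{theorem}

\begin{proof}
\emph{Stability and comparison.}
The proofs of Lemmas~\ref{lm:usc} and~\ref{lm:barrier} and of Proposition~\ref{pr:stab} are unchanged, except that $-n/r-n$ replaces $-n/r$ in the definition of $C_r$, and $\p_j(y-e,\cdot)$ replaces $\p_j$.

Lemma~\ref{lm:key} is only needed when $|\zeta_0|\le2r$. For small $\rho$ and $\theta$, the vector $e$ in its proof then satisfies $|e|\le3r$, and $d_1,d_2<r^2$ on $O_\theta$ because $m=O(\rho^2)$. We use the shift $0$ for $E$ and the shift $e$ for $A^c$. This gives
\[
z_1(y)\in\pa_p\p(y,\nabla d_1(y)),\qquad-z_2(y)\in\pa_p\p(y,-\nabla d_2(y)).
\]
The base point is the same, so Step 2 applies with the bound $|z_i|\le\Lambda$. We obtain \eqref{key} with the last arguments replaced by $\kappa\pm(r\kappa^2/(3n)-nr)$.

If $\kappa^2\ge6n^2$, then $r\kappa^2/(3n)-nr\ge r\kappa^2/M$, and (F2) applies as before. Otherwise all curvature arguments lie in a bounded interval independent of $r$, and removing the terms $nr$ changes $F$ by $O(r)$. So the proof of \eqref{comp} works with a larger $L$.

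\emph{The smooth case.}
In Proposition~\ref{pr:smooth}, Steps 1 and 3 only acquire the bounded lower order term coming from \eqref{curvx}. In Step 2 we take $Q:=D_p^2\p(0,p)$, so that \eqref{expand} still holds. Put
\[
y_1:=y_0-e,\qquad Q_x:=D^2_p\p(x,p),\qquad\kappa_1:=\tr(Q_{y_1}X)+b(y_1,p).
\]
We have to show that $\kappa_1\le k(y_0)$. Inequality \eqref{vY} now reads
\[
v\le F(x_0,t_0,\nu,\kappa_0),\qquad\kappa_0:=\tr(Q_{x_0}Y)+b(x_0,p).
\]
Below, $C$ depends only on $N$ and $\Lambda$. Since $d(y_0)<r^2$, we have $|x_0-y_1|\le Cr$. By (A2), $|b|\le C$ and $|b(x_0,p)-b(y_1,p)|\le Cr$. By (A1),
\[
Q_{x_0}\le CQ,\qquad(1+Cr)^{-1}Q_{x_0}\le Q_{y_1}\le(1+Cr)Q_{x_0}.
\]
Simultaneous diagonalization gives linearly independent $\sigma_l$ and $\theta_l>0$ with
\[
Q_{x_0}=\sum_l\sigma_l\otimes\sigma_l,\qquad Q_{y_1}=\sum_l\theta_l^2\,\sigma_l\otimes\sigma_l,\qquad|\theta_l-1|\le Cr.
\]
As $\sigma_l\otimes\sigma_l\le CQ$, there are $q_l$ with $Qq_l=\sigma_l$ and $Qq_l\cdot q_l\le C$. Relations \eqref{upper} and \eqref{diag} only use $Qq_l=\sigma_l$, so they remain valid. The first gives $\kappa_1\le C/r$.

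Given $\beta\in\R$, define $\beta_l$ by $1+r\beta_l=(1+r\beta)\theta_l$. Then $|\beta_l|\le C(1+|\beta|)$. Also $|b(x_0,p)-(1+r\beta)^2b(y_1,p)|\le Cr(1+\beta^2)$. Summing \eqref{diag} we thus get
\[
\kappa_0\ge(1+r\beta)^2\kappa_1-Cr(1+\beta^2).
\]
We fix $n$ larger than these constants $C$. For $c<\kappa_1$, the choice $\beta=c/(n-rc)$ gives $\kappa_0\ge\Theta_r(c)-nr$. Hence $c\le k(y_0)$, as required.

\emph{Existence.}
The regularization \eqref{reg}, applied in the variable $p$, produces smooth $\p_j$ satisfying (A1) and (A2) with the same $\Lambda$. It remains to check \cite[(3.14)]{CIL} for the approximate equations.

Fix $j$. On $p^\perp$, the matrix $|p|D_p^2\p_j(x,p)$ is bounded, uniformly positive definite and Lipschitz in $x$. So the square root of $D_p^2\p_j(x,p)$ is $C_j|p|^{-1/2}$-Lipschitz in $x$. Let $p=\alpha(x-y)\ne0$, and let $X,Y$ satisfy $Xh\cdot h-Yh'\cdot h'\le3\alpha|h-h'|^2$ for all $h,h'$. Testing with the columns of the square roots gives
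\[
\tr(D_p^2\p_j(x,p)X)-\tr(D_p^2\p_j(y,p)Y)\le C_j|x-y|.
\]
Since the lower order term is Lipschitz in $x$, and $F_j$ is Lipschitz in $(x,\kappa)$ and monotone, we get
\[
H_j(y,t,p,Y)-H_j(x,t,p,X)\le C_j\alpha|x-y|^2.
\]
This is the required condition. The rest of the proofs of Theorem~\ref{th:main} and Corollary~\ref{cor} is unchanged.
\end{proof}

\section{Conclusion and perspectives}

For spatially homogeneous laws, convexity of $\p$ together with continuity and monotonicity of $F$ is enough for a well-posed level set flow. This flow is the common limit of all smooth and all crystalline approximations.

Some questions are left open. The argument freezes the time, so it needs $F$ to be continuous in $t$. It does not recover the forcing terms, merely measurable in time, which \cite{CMNP1} allows for linear laws with convex mobility. We have not studied minimizing movements for the new laws. Finally, we do not claim that (A1) and (A2) are optimal. Proposition~\ref{pr:counter} only shows that they cannot be replaced by smooth dependence of the vertices of the Wulff shape on $x$.

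\begin{thebibliography}{99}

\bibitem{ADMS} C.~A. Antonini, A. De Rosa, M. Morini and S. Stuvard, \emph{Elliptic regularization for anisotropic mean curvature flow}, arXiv:2611.27789.

\bibitem{CMNP1} A. Chambolle, M. Morini, M. Novaga and M. Ponsiglione, \emph{Existence and uniqueness for anisotropic and crystalline mean curvature flows}, J. Amer. Math. Soc. 32 (2019).

\bibitem{CMNP2} A. Chambolle, M. Morini, M. Novaga and M. Ponsiglione, \emph{Generalized crystalline evolutions as limits of flows with smooth anisotropies}, Anal. PDE 12 (2019).

\bibitem{CMP} A. Chambolle, M. Morini and M. Ponsiglione, \emph{Existence and uniqueness for a crystalline mean curvature flow}, Comm. Pure Appl. Math. 70 (2017).

\bibitem{CGG} Y.-G. Chen, Y. Giga and S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991).

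\bibitem{CIL} M.~G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{EG} L.~C. Evans and R.~F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{ES} L.~C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991).

\bibitem{GG} M.-H. Giga and Y. Giga, \emph{Generalized motion by nonlocal curvature in the plane}, Arch. Ration. Mech. Anal. 159 (2001).

\bibitem{GGP} M.-H. Giga, Y. Giga and N. Po\v z\'ar, \emph{Periodic total variation flow of non-divergence type in $\R^n$}, J. Math. Pures Appl. 102 (2014).

\bibitem{Giga} Y. Giga, \emph{Surface evolution equations. A level set approach}, Birkh\"auser, 2006.

\bibitem{GP1} Y. Giga and N. Po\v z\'ar, \emph{A level set crystalline mean curvature flow of surfaces}, Adv. Differential Equations 21 (2016).

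\bibitem{GP2} Y. Giga and N. Po\v z\'ar, \emph{Approximation of general facets by regular facets with respect to anisotropic total variation energies and its application to crystalline mean curvature flow}, Comm. Pure Appl. Math. 71 (2018).

\bibitem{GP3} Y. Giga and N. Po\v z\'ar, \emph{Viscosity solutions for the crystalline mean curvature flow with a nonuniform driving force term}, SN Partial Differ. Equ. Appl. 1 (2020).

\bibitem{GP4} Y. Giga and N. Po\v z\'ar, \emph{Motion by crystalline-like mean curvature: a survey}, Bull. Math. Sci. 12 (2022).

\bibitem{IS} H. Ishii and P.~E. Souganidis, \emph{Generalized motion of noncompact hypersurfaces with velocity having arbitrary growth on the curvature tensor}, Tohoku Math. J. 47 (1995).

\bibitem{Sch} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem{Soner} H.~M. Soner, \emph{Motion of a set by the curvature of its boundary}, J. Differential Equations 101 (1993).

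\end{thebibliography}

\end{document}
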